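\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Sn}{Sn}
\DeclareMathOperator{\SO}{SO}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\kf}{\mathfrak f}
\newcommand{\ka}{\mathfrak a}
\newcommand{\km}{\mathfrak m}
\newcommand{\vp}{\varphi}
\newcommand{\tvp}{\widetilde{\varphi}}

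\begin{document}

\title[Isotropy over function fields of curves over number fields]{Isotropy of quadratic forms of rank at most $8$ over function fields of curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve over a number field $k$. We give a necessary and sufficient condition for an arbitrary quadratic form of rank at most $8$ over $k(C)$ to be isotropic, in terms of local data and of the index of its even Clifford algebra. In ranks $7$ and $8$, and in the absence of hyperbolic signatures, it shows that the Hasse principle can only fail if this index equals $8$. We deduce it from an isotropy theorem for forms of any rank with a proper subform of even rank and trivial discriminant.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Hasse--Minkowski theorem and function fields}

A quadratic form over a number field $k$ is isotropic as soon as it is isotropic over all completions $k_v$ of $k$. This article studies the same question over the function field $F=k(C)$ of a geometrically connected smooth projective curve $C$ over $k$.

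There are two kinds of local fields to consider: the fields $F_v=k_v(C_v)$ attached to the places $v$ of $k$, and the completions $F_P$ of $F$ at the closed points $P$ of $C$. We call a form over $F$ \textit{locally isotropic} if it is isotropic over all of them. Such a form may be anisotropic. For instance, by the Amer--Brumer theorem, the quartic del Pezzo surface of Birch and Swinnerton-Dyer \cite{BSD} gives an example of rank $5$ over $\Q(t)$.

Positive results are available for special forms. Kato's local-global principle \cite{Kato} handles neighbours of $3$-fold Pfister forms. The work of Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CTSSD} applies to pencils $q_1+tq_2$ over $k(t)$. The forms $q\perp\langle -f\rangle$, where $q$ is a form of rank $\geq 5$ with \textit{constant} coefficients, were treated by Pourchet \cite{Pourchet} when $C=\PP^1_k$, and by Benoist \cite[Theorem 1.2]{Benoist} for any curve. This is how Benoist proved that the Pythagoras number of $F$ is at most $5$.

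We allow arbitrary coefficients. A global invariant then enters. If $\vp$ has rank $n$, the simple factors of its even Clifford algebra $C_0(\vp)$ have degree $2^{\lfloor (n-1)/2\rfloor}$ over their centers. We let $\ind(\vp)$ be their common index. It is smaller than the degree if $\vp$ is isotropic and $n\geq 3$.

\begin{thm}
\label{main1}
Let $\vp$ be a quadratic form of rank $n\in\{7,8\}$ over $F$ whose signature is neither $(n-1,1)$ nor $(1,n-1)$ at any ordering of $F$. Then $\vp$ is isotropic if and only if it is locally isotropic and $\ind(\vp)\leq 4$.
\end{thm}

The hypothesis on signatures is empty if $k$ is totally imaginary. No assumption is made on the Tate--Shafarevich group of the Jacobian of $C$, nor on the reduction of $C$ and $\vp$ at the dyadic places.

\subsection{The isotropy criterion}
\label{parcrit}

To cover the other ranks and signatures, one must ask that the local isotropic vectors be compatible with one another.

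Write $\vp=\langle a_1,\dots,a_n\rangle$. Two isotropic vectors over an extension $E$ of $F$ are said to be \textit{equivalent} if they lie in the same orbit under the kernel $\Omega(\vp_E)\subset\SO(\vp)(E)$ of the spinor norm. If $Q$ is a closed point of $C_v$, let $F_{v,Q}$ be the completion of $F_v$ at $Q$. A vector over a discretely valued field is \textit{primitive} if the least valuation of its coordinates is $0$.

We say that $\vp$ is \textit{coherently isotropic} if there exist a finite set $\Sigma$ of closed points of $C$ containing the zeros and poles of the $a_i$, isotropic vectors $\xi_P\in F_P^n$ for $P\in\Sigma$, and isotropic vectors $\xi_v\in F_v^n$ for all places $v$, such that the following holds for all $v$ and all closed points $Q$ of $C_v$:
\begin{enumerate}[label=(\alph*)]
\item
\label{coha}
if $Q$ lies above $P\in\Sigma$, then $\xi_v$ is equivalent to $\xi_P$ over $F_{v,Q}$;
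\item
\label{cohb}
otherwise, $\xi_v$ is equivalent over $F_{v,Q}$ to a primitive vector.
\end{enumerate}

\begin{thm}
\label{main2}
A quadratic form $\vp$ of rank $3\leq n\leq 8$ over $F$ is isotropic if and only if it is coherently isotropic and $\ind(\vp)<2^{\lfloor (n-1)/2\rfloor}$.
\end{thm}

The next statement, in which the rank is unrestricted and no index appears, is the heart of the article.

\begin{thm}
\label{main3}
Let $\vp=q\perp\psi$ be a quadratic form over $F$, where $q$ has even rank $\geq 4$ and trivial discriminant, and $\psi$ has rank $\geq 1$. Then $\vp$ is isotropic if and only if it is coherently isotropic.
\end{thm}

A form of rank $5$ over $k$ has a subform of rank $4$ and trivial discriminant \cite[Proposition 8]{Pourchet}. Theorem \ref{main3} therefore applies to the forms considered by Pourchet and Benoist.

\subsection{Analyzing the criterion}

A coherently isotropic form is locally isotropic. The converse holds in rank $\geq 7$ if no hyperbolic signature occurs (Proposition \ref{automatic}).

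In general, conditions \ref{coha} and \ref{cohb} restrict the parity of the order of $\xi_v$ at certain points. Enlarging $\Sigma$ and rescaling the $\xi_P$ amounts to twisting by a divisor of $C$. This freedom plays the role of the line bundle $\mathcal M$ in \cite[Theorem 1.2]{Benoist}. The obstruction is not vacuous: over $\Q(\sqrt2)(t)$, the form $\langle 1,1,1,1,1,\sqrt2,-\sqrt2(t^2+1)\rangle$ is locally isotropic, but anisotropic by \cite[Corollary 5.6]{Benoist}.

Our results fall short of an unconditional Hasse principle in ranks $7$ and $8$, because we do not know how to remove the hypothesis $\ind(\vp)\leq 4$ from Theorem~\ref{main1}. The expected period-index bound for these fields, according to which the index divides the square of the period, predicts that it is always satisfied. We do not prove this bound; see \cite{LPS} for its relation with Colliot-Th\'el\`ene's conjecture on zero-cycles. Theorem \ref{main1} shows that it is the only missing ingredient. Families of forms for which the Hasse principle follows are listed in Corollary \ref{coros}.

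\subsection{Proving Theorem \ref{main3}}

Over a field of cohomological dimension $2$, a form $q$ as in Theorem \ref{main3} is universal, because every scalar is a similarity factor of $q$. This classical remark links isotropy with the index of Clifford algebras (see \cite{Kahn, Barry}). Over $F$, Kato's theorems provide a substitute: a function which is close enough to $1$, in an adelic sense, is a similarity factor of $q$. Combining Kato's local-global principle with an openness property drawn from his local criterion is the strategy of \cite{Benoist}.

It thus suffices to find vectors $X$ and $y$ such that $-q(X)/\psi(y)$ is close to $1$. Two difficulties arise that are absent from \cite{Benoist}. First, the Clifford invariant of $q$ may be nontrivial at infinitely many places of $k$. We deal with them by prescribing jets of $X$ and $y$ along the ramification divisor, and by approximating integrally. Second, approximating a local solution separates the zeros of $q(X)$ from those of $\psi(y)$, so that their quotient is not close to $1$. We therefore choose $y$ first. We then apply the Hasse--Minkowski theorem over the residue fields of the zeros of $\psi(y)$, to make $q(X)$ exactly divisible by $\psi(y)$.

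Theorem \ref{main2} also requires the case of forms of rank $8$ and trivial discriminant (Proposition \ref{rank8}). It amounts to dividing a degree $3$ cohomology class by a biquaternion class, in the spirit of the theorems of Parimala and Suresh on division by a symbol \cite{PS10, Suresh}.

\subsection{Organization of the text}

Section \ref{secsim} produces similarity factors. Section \ref{seclocal} studies coherence and normalizes the local isotropic vectors. The theorems above are proven in Section \ref{secglobal}.

\subsection{Notation and conventions}

Quadratic forms are nondegenerate, and isotropic vectors are nonzero. The polar form of $\vp$ is $b(x,y)=\vp(x+y)-\vp(x)-\vp(y)$, and $h$ is the hyperbolic plane. Discriminants are signed, so $I^2E$ consists of the classes of forms of even rank and trivial discriminant over $E$. We use the invariants $e_i:I^iE\to H^i(E,\Z/2)$, whose kernels are $I^{i+1}E$ (see \cite[\S 16]{EKM}), and we write $\{\lambda\}\in H^1(E,\Z/2)$ for the class of $\lambda\in E^*$. A signature is \textit{hyperbolic} if it equals $(n-1,1)$ or $(1,n-1)$.

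We let $\cO_P$ and $\cO_Q$ be the valuation rings of $F_P$ and $F_{v,Q}$, and $\cO_v$ that of $k_v$ if $v$ is finite. Finite sets $S$ of places of $k$ always contain the archimedean places, and $\cO_S$ is the ring of $S$-integers. By strong approximation, if $v_0\notin S$, every nonzero ideal of $\cO_{S\cup\{v_0\}}$ is dense in $\prod_{v\in S}k_v$.

\section{Similarity factors}
\label{secsim}

\subsection{Kato's theorems}

We rely on \cite[Theorem 0.8\,(2) and Proposition 5.2]{Kato}, in the following form (see also \cite[\S 2.1]{Benoist}).

\begin{thm}[Kato]
\label{kato}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item
The map $H^3(F,\Z/2)\to\prod_vH^3(F_v,\Z/2)$ is injective.
\item
Let $v$ be finite and let $Y$ be a proper regular model of $C_v$ over $\cO_v$. A class in $H^3(F_v,\Z/2)$ vanishes if its residues at all codimension $1$ points of $Y$ vanish. The residue at such a point only depends on the image of the class in the henselization of $F_v$ at this point.
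\end{enumerate}
\end{thm}

\begin{cor}
\label{hyperbolic}
Let $\theta\in I^3F$. Assume that $e_3(\theta)$ vanishes over $F_v$ for all finite $v$, and that $\theta$ has signature zero at all orderings of $F_v$ for all real $v$. Then $\theta=0$.
\end{cor}

\begin{proof}
If $I^jE(\sqrt{-1})=0$, then $I^jE$ is torsion-free \cite[Corollary 35.27]{EKM}, so its elements are detected by signatures, by Pfister's local-global principle. This applies to $I^3F_v$ for $v$ archimedean, and shows that $\theta$ vanishes over these fields. By Theorem \ref{kato}\,(i), one has $\theta\in I^4F$. As $F(\sqrt{-1})$ has cohomological $2$-dimension $3$, the same remark applies to $I^4F$. Every ordering of $F$ extends to some $F_v$, hence $\theta=0$.
\end{proof}

\subsection{An affine curve}
\label{parsetup}

Fix a form $q$ whose class lies in $I^2F$, and set $\alpha:=e_2(q)$. For $\lambda\in F^*$, one has $e_3(q\perp-\lambda q)=\alpha\cdot\{\lambda\}$.

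By Tsen's theorem, there is a totally imaginary finite Galois extension $k'$ of $k$ such that $q$ is hyperbolic over $k'(C)$. Choose a closed point $Z\in C$ whose residue field contains $k'$. There are infinitely many such points, as one sees by pulling back points of $\PP^1_k$. Since $F_Z$ contains $k'(C)$, the class $\alpha$ dies in $F_Z$. We set
\[
R:=\cO(C\setminus Z)\quad\text{and}\quad R_v:=R\otimes_kk_v,
\]
and we fix nonconstant generators $t_1,\dots,t_s$ of the $k$-algebra $R$. We also define $A_S:=\cO_S[t_1,\dots,t_s]\subset R$, and $A_v:=\cO_v[t_1,\dots,t_s]\subset R_v$ for $v$ finite.

A closed point $Q\in C_v$ is said to be \textit{split} if $\alpha$ dies in the henselization of $F_v$ at $Q$, or equivalently in $F_{v,Q}$. If $\alpha$ is unramified at $Q$, this means that $\alpha(Q)=0$. The points above $Z$ are split, as are the points with residue field $\mathbb C$.

\begin{lem}
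\label{splitopen}
If $v$ is finite, the set of points of $C(\overline{k}_v)$ that lie over a split closed point is open for the $v$-adic topology.
\end{lem}

\begin{proof}
Let $x_0$ be such a point. There exist a connected curve $U$ over $k_v$ such that $\alpha$ dies in $k_v(U)$, and an \'etale morphism $U\to C_v$ such that $x_0$ lifts to $U(k_v(x_0))$. Near $x_0$, this morphism has an analytic section defined over $k_v(x_0)$. If $x$ is close to $x_0$, then $k_v(x_0)\subset k_v(x)$ by Krasner's lemma. So $x$ lifts to $U(k_v(x))$, and $k_v(U)$ embeds in the henselization of $F_v$ at the image of $x$.
\end{proof}

\subsection{Functions close to $1$}

We attach a Fr\'echet $k_v$-algebra $B_v$ to each noncomplex place $v$. If $v$ is real, the manifold $C_v(\R)$ is compact and does not meet $Z$. We let $B_v$ be its algebra of $C^\infty$ functions, which may be zero.

Suppose that $v$ lies above a prime $p$, and fix a proper regular model $Y$ of $C_v$. The finite morphism $t_j:C\to\PP^1_k$ has no pole other than $Z$. By Lemma \ref{splitopen} and the continuity of roots, the function $|t_j|$ is bounded on the nonsplit points of $C_v$. We can thus fix an integer $m$ such that the $p^mt_j$ take integral values at all nonsplit points, and are regular at the generic points of the special fiber of $Y$. Set
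\[
\Lambda_v:=\cO_v[p^mt_1,\dots,p^mt_s]\quad\text{and}\quad B_v:=\widehat{\Lambda}_v[1/p],
\]
where the hat denotes $p$-adic completion.

\begin{prop}
\label{open}
Let $v$ be a noncomplex place of $k$.
\begin{enumerate}[label=(\roman*)]
\item
The image of $R_v$ is dense in $B_v$, and nonzero elements of $R_v$ are not zero divisors in $B_v$. If $\kf\subset R_v$ is a nonzero ideal, then $\kf B_v$ is closed and $R_v/\kf\to B_v/\kf B_v$ is surjective.
\item
A maximal ideal $\km\subset R_v$ with $\km B_v=B_v$ is a split point.
\item
Let $\lambda\in R_v\setminus\{0\}$ be close enough to $1$ in $B_v$. If $v$ is real, then $\lambda$ is positive on $C_v(\R)$. If $v$ is finite, then $\alpha\cdot\{\lambda\}=0$ over $F_v$.
\end{enumerate}
\end{prop}

\begin{proof}
If $v$ is real, density is the Weierstrass approximation theorem. A nonzero element of $R_v$ has finitely many zeros, and $\kf B_v$ is defined by the vanishing of finitely many derivatives. If $v$ is finite, the algebra $B_v$ is flat over $R_v$, and it is affinoid, so its ideals are closed \cite[6.1.1/3]{BGR}. In both cases, the image of $R_v/\kf$ in the Hausdorff space $B_v/\kf B_v$ is dense and finite-dimensional. This proves (i).

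Evaluation at a nonsplit point extends to $B_v$, which proves (ii).

Assertion (iii) is clear if $v$ is real. If $v$ is finite, an element $\lambda\in R_v$ close to $1$ belongs to $1+4p\Lambda_v$. By Hensel's lemma and the choice of $m$, it is a square in the henselizations of $F_v$ at the generic points of the special fiber of $Y$ and at the nonsplit points of $C_v$. At the other codimension $1$ points of $Y$, the class $\alpha$ itself dies. Apply Theorem \ref{kato}\,(ii).
\end{proof}

At almost all places, a congruence suffices.

\begin{prop}
\label{good}
Let $a\in R$ be nonconstant and such that $\alpha$ is unramified on $\Spec(R[1/a])$. For all but finitely many finite places $v$ and all $\lambda\in 1+aA_v$, the zeros of $\lambda$ on $\Spec(R_v)$ are split, and $\alpha\cdot\{\lambda\}=0$ over $F_v$.
\end{prop}

\begin{proof}
Let $\Sigma\neq\varnothing$ be the zero locus of $a$. For $S$ large enough, we may assume the following. One has $1/2\in\cO_S$ and $a\in A_S$. The curve $C$ has a smooth projective model $\cC$ over $\cO_S$ with geometrically connected fibers. The closures $\overline\Sigma$ and $\overline Z$ are disjoint, and $\cC\setminus\overline Z=\Spec(A_S)$. Finally, $\alpha$ extends to $\cC\setminus\overline\Sigma$.

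Fix $v\notin S$ and work on $\cC_{\cO_v}$. The function $\lambda$ is invertible at all points of $\overline\Sigma$. In particular, it is invertible at the generic point of the special fiber, and $\alpha\cdot\{\lambda\}$ has no residue there. Moreover, the closure of a zero $Q$ of $\lambda$ avoids $\overline\Sigma$. So $\alpha(Q)$ comes from the Brauer group of the ring of integers of a local field, and vanishes. It follows that $\alpha\cdot\{\lambda\}$ has no residue on $\Spec(R_v[1/a])$. It has none above $Z$, where $\alpha$ dies, nor above $\Sigma$, where $\lambda$ takes the value $1$. Apply Theorem \ref{kato}\,(ii).
\end{proof}

\section{Local isotropic vectors}
\label{seclocal}

\subsection{Equivalence of isotropic vectors}

Let $\vp=h\perp\tvp$ be a form of rank $n\geq 5$ over a field $E$ of characteristic $0$. Let $(e,e')$ be a basis of $h$ made of isotropic vectors with $b(e,e')=1$, and let $W$ be the space underlying $\tvp$. Any isotropic vector may serve as $e$. For $w\in W$, the \textit{Eichler transformation}
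\[
z\longmapsto z+b(z,e')w-b(z,w)e'-\vp(w)b(z,e')e'
\]
sends $e$ to $e+w-\vp(w)e'$. It is classical that these transformations, together with those obtained by exchanging $e$ and $e'$, generate $\Omega(\vp)$ (see \cite[Chapter 6]{HO}). The map
\begin{equation}
\label{chart}
w\longmapsto[e+w-\vp(w)e']
\end{equation}
is an open immersion of the affine space $W$ in the projective quadric $\{\vp=0\}$.

Let $\Sn(\tvp)\subset E^*$ be the group of spinor norms of $\tvp$. It is generated by the products of two nonzero values of $\tvp$.

\begin{lem}
\label{orbits}
If $g\in\SO(\vp)(E)$ has spinor norm $c$, then $ge$ is equivalent to $ce$. If $c\in\Sn(\tvp)$, for instance if $c$ is a square, then $ce$ is equivalent to $e$.
\end{lem}

\begin{proof}
The rotation $\rho_c$ that multiplies $e$ by $c$ and $e'$ by $c^{-1}$, and fixes $W$, has spinor norm $c$. For the first assertion, use $g\rho_c^{-1}$. For the second, compose $\rho_c$ with a rotation of $W$ of spinor norm $c$.
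\end{proof}

By Witt's theorem, every isotropic vector is of the form $ge$. Recall also that a form of rank $\geq 3$ over a $p$-adic field $K$ has group of spinor norms $K^*$ \cite[91:6]{OM}.

\subsection{Coherence}

We return to a form $\vp=\langle a_1,\dots,a_n\rangle$ over $F$.

\begin{lem}
\label{enlarge}
Assume that $\vp$ is coherently isotropic, and let $\Sigma$ be as in \S\ref{parcrit}. Then $\vp$ is locally isotropic. If $n\geq 5$, one may replace $\Sigma$ by any larger finite set.
\end{lem}

\begin{proof}
Let $P\notin\Sigma$ be a closed point, with residue field $l$. The residue fields of the points $Q$ of the various $C_v$ above $P$ are the completions of $l$. The existence of the $\xi_v$ shows that the reduction of $\vp$ at $P$ is isotropic over all of them. By the Hasse--Minkowski theorem and Hensel's lemma, there is a primitive isotropic vector $e\in\cO_P^n$. This proves the first assertion.

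Suppose that $n\geq 5$. Let $Q\in C_v$ lie above $P$, and write $\cO_Q=K[[t]]$. The vector $e$ splits off a hyperbolic plane over $\cO_Q$, with unimodular complement $\tvp$ of rank $\geq 3$. By \ref{cohb} and Witt's theorem over $\cO_Q$, the vector $\xi_v$ is equivalent to $ge$ for some $g\in\SO(\vp)(\cO_Q)$. The spinor norm of $g$ is the class of a unit. By Lemma \ref{orbits}, the vector $\xi_v$ is therefore equivalent to $ce$ for some $c\in K^*$, and one may take $c=1$ if $K\neq\R$, and $c=\pm1$ if $K=\R$. Define $\xi_P$ to be the product of $e$ by an element of $l^*$ having the required signs at the real places of $l$.
\end{proof}

\begin{prop}
\label{automatic}
Assume that $n\geq 7$ and that $\vp$ has hyperbolic signature at no ordering of $F$. If $\vp$ is locally isotropic, it is coherently isotropic.
\end{prop}

\begin{proof}
It suffices to show that all isotropic vectors over $E:=F_{v,Q}=K((t))$ are equivalent. By Lemma \ref{orbits}, it is enough to check that $\Sn(\tvp)=E^*$. This is clear if $\tvp$ is isotropic. Otherwise, write $\tvp=\theta_0\perp t\theta_1$, where $\theta_0$ and $\theta_1$ are anisotropic over $K$. As $\tvp$ has rank $\geq 5$, one has $K\neq\mathbb C$. If $K=\R$, the $\theta_i$ are definite. Then $\tvp$ is definite at one of the two orderings of $E$, contrary to our hypothesis. So $K$ is $p$-adic and the $\theta_i$ have rank $\leq 4$. One of them has rank $\geq 3$, hence $K^*\subset\Sn(\tvp)$. Both are nonzero, hence $\Sn(\tvp)$ contains an element of odd valuation. As it contains the squares, it equals $E^*$.
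\end{proof}

\subsection{Moving the poles}

The next proposition lets us push all the poles of a local solution to $Z$. The first half of its proof is the usual strong approximation argument for isotropic groups (compare \cite{Harder}).

\begin{prop}
\label{move}
Fix a nonconstant $a\in R_v$. Let $\vp=q\perp\psi$ be a diagonal form of rank $n\geq 5$ with coefficients in $R_v[1/a]^*$, where $q$ has rank $r\geq 4$. Let $e\in F_v^n$ be an isotropic vector which is equivalent to a primitive vector at every closed point of $\Spec(R_v[1/a])$. For each zero $Q$ of $a$ on $\Spec(R_v)$, let $\xi_Q\in\cO_Q^n$ be equivalent to $e$.

Then, for all $N\geq 1$, there is an isotropic vector $(x,y)\in R_v^r\times R_v^{n-r}$ congruent to each $\xi_Q$ modulo $a^N$, such that $x$ vanishes nowhere on $\Spec(R_v[1/a])$.
\end{prop}

\begin{proof}
Choose $e'$ and $W$ as above, and a basis $(w_i)$ of $W$. Let $T\subset\Spec(R_v)$ be a finite set of closed points containing the zeros of $a$, with complement $U$, such that $(e,e',w_1,\dots,w_{n-2})$ is a basis of $\cO(U)^n$.

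If $Q\in T$ is not a zero of $a$, let $\xi_Q$ be a primitive vector equivalent to $e$. Applying to it an Eichler transformation defined over $\cO_Q$, and using (\ref{chart}) over the residue field, we may assume that its first $r$ coordinates do not all vanish at $Q$.

For each $Q\in T$, write $\xi_Q=g_Qe$, where $g_Q$ is a product of Eichler transformations relative to $(e,e')$, with parameters in $W\otimes F_{v,Q}$. After inserting trivial factors, these products have the same shape for all $Q$. By the Chinese remainder theorem, the ring $\cO(U)$ is dense in $\prod_{Q\in T}F_{v,Q}$. Approximating the parameters, we get $g\in\SO(\vp)(\cO(U))$ such that $ge$ is as close as we wish to $\xi_Q$ for all $Q\in T$. We replace the basis $(e,e',w_i)$ by its image under $g$.

Let $c_1,c_2\in R_v$ generate a high power of the ideal of $T$. For $(s_{ij})\in k_v^{2(n-2)}$, set
\[
w:=\sum_{i,j}s_{ij}c_jw_i\quad\text{and}\quad (x,y):=e+w-\vp(w)e'.
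\]
This isotropic vector is regular on $U$ and close to $\xi_Q$ for $Q\in T$. It remains to choose the $s_{ij}$ so that $x$ has no zero on $U$. At a geometric point of $U$, the value of $w$ is a surjective linear function of the $s_{ij}$. The quadric has dimension $n-2$, and its subset $\{x=0\}$ has dimension $\leq n-r-1\leq n-5$. In view of (\ref{chart}), the vanishing of $x$ at this point is a condition of codimension $\geq 3$ on the $s_{ij}$. As $U$ is a curve, a general choice works.
\end{proof}

\section{Curves over number fields}
\label{secglobal}

\subsection{The isotropy theorem}

\begin{proof}[Proof of Theorem \ref{main3}]
An isotropic form is coherently isotropic: take all the $\xi_P$ and $\xi_v$ equal to one isotropic vector, and let $\Sigma$ contain the points where it is not primitive. Conversely, assume that $\vp$ is coherently isotropic, in some orthogonal basis and with respect to a set $\Sigma_0$. Let $r$ be the rank of $q$.

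\begin{Step}
Choice of jets and of a set of places.
\end{Step}

We use the notation of \S\ref{parsetup}, with $Z\notin\Sigma_0$. Diagonalize $q$ and $\psi$ with coefficients in $R$. Choose a nonconstant $a\in R$ vanishing on $\Sigma_0$, such that these coefficients and the change of basis are invertible over $R[1/a]$. By Lemma \ref{enlarge}, conditions \ref{coha} and \ref{cohb} hold for the zero locus $\Sigma$ of $a$. Away from $Z$, they remain valid in the new basis, which we use from now on.

Write $\xi_P=(x_P,y_P)$ according to the decomposition $q\perp\psi$. The quadric $\{\vp=0\}$ is irreducible and not contained in $\{q=0\}$. Using (\ref{chart}) and multiplying by a square, we may thus replace $\xi_P$ by an equivalent integral vector with $q(x_P)\neq 0$. Fix $M\geq 0$ with $M\geq\ord_P q(x_P)$ for all $P\in\Sigma$, and set $N:=2M+1$.

By the Chinese remainder theorem, there exist $(x_0,y_0)\in R^n$ congruent to each $\xi_P$ modulo $a^N$, and $u\in a^{-M}R$ with $uq(x_0)\in 1+aR$. As $q(x_0)+\psi(y_0)\in a^NR$, one also has $-u\psi(y_0)\in1+aR$.

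Choose $S$ so that Proposition \ref{good} applies outside of $S$, so that $A_S$ contains $a$, $ua^M$ and the coefficients of $\vp$, $x_0$ and $y_0$, and so that $uq(x_0)$ and $-u\psi(y_0)$ belong to $1+aA_S$. Let $v_0\notin S$ be a place that splits completely in $k'$, and set $A:=A_{S\cup\{v_0\}}$. Then
\begin{equation}
\label{congruence}
uq(x),\ -u\psi(y)\in 1+aA\quad\text{for all }(x,y)\in(x_0,y_0)+a^{M+1}A^n.
\end{equation}
Let $S^*$ be the set of noncomplex places in $S$. By strong approximation and Proposition \ref{open}\,(i), the ring $A$ has dense image in $\prod_{v\in S^*}B_v$. Note that $\alpha$ vanishes over $F_{v_0}$.

\begin{Step}
Choice of $y$.
\end{Step}

For $v\in S^*$, Proposition \ref{move} provides an isotropic vector $(x_v,y_v)\in(x_0,y_0)+a^NR_v^n$ such that $x_v$ has no zero on $\Spec(R_v[1/a])$. The ideal $b(x_v,R_v^r)$ is trivial away from $\Sigma$ and contains $q(x_v)$, hence it contains $a^M$. Choose $w_v\in R_v^r$ with $b(x_v,w_v)=a^M$.

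Write $y_v=y_0+a^N\delta_v$. Let $\delta\in A^{n-r}$ be close to $\delta_v$ in $B_v^{n-r}$ for all $v\in S^*$, and set
\[
y:=y_0+a^N\delta\quad\text{and}\quad f:=-\psi(y).
\]
Then $f\neq0$ by (\ref{congruence}), and $f-q(x_v)=\psi(y_v)-\psi(y)=a^N\eta_v$ with $\eta_v$ close to $0$ in $B_v$. We may therefore define
\[
s_v:=\frac{2a\eta_v}{1+\sqrt{1+4a\eta_vq(w_v)}}\in aB_v\quad\text{and}\quad X_v:=x_v+a^Ms_vw_v\in B_v^r.
\]
Since $s_v+q(w_v)s_v^2=a\eta_v$, and since $s_v$ is close to $0$, one has
\begin{equation}
\label{Xv}
q(X_v)=f,\qquad X_v\equiv x_0\bmod a^{M+1},\qquad b(X_v,w_v)\in a^MB_v^*.
\end{equation}
From now on, the vector $y$ is fixed.

\begin{Step}
Solving $q=0$ along the zeros of $f$.
\end{Step}

Let $\kf\subset R$ be the part of the ideal $fR$ that is prime to $a$. It contains $uf$. Let $V$ be the $k$-variety of unimodular isotropic vectors of $q$ over the finite $k$-algebra $R/\kf$, that is, the Weil restriction of the punctured affine cone $\{q=0\}$. It is smooth and geometrically irreducible.

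Let $Q\in C_v$ be a split point in the support of $R_v/\kf R_v$, whose residue field is not $\R$. The reduction of $q$ at $Q$ lies in $I^3$ of a nonreal local field, so it is hyperbolic. By Hensel's lemma, $q$ has a unimodular isotropic vector over the corresponding local factor of $R_v/\kf R_v$.

If $v$ is complex or equal to $v_0$, all points are split. If $v\notin S\cup\{v_0\}$, the points in the support of $R_v/\kf R_v$ are zeros of $uf$, so they are split by (\ref{congruence}) and Proposition \ref{good}. In these cases, $V(k_v)\neq\varnothing$.

If $v\in S^*$, then (\ref{Xv}) shows that $X_v$ is a unimodular isotropic vector over $B_v/\kf B_v$, which is a quotient of $R_v/\kf R_v$. It lifts to the local factors of $R_v/\kf R_v$ that survive in this quotient, by smoothness. The other factors are supported at nonreal points, which are split by Proposition \ref{open}\,(ii). So $X_v\bmod\kf$ lifts to a point of $V(k_v)$.

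The Hasse--Minkowski theorem over the residue fields of $R/\kf$ and Hensel's lemma now show that $V(k)\neq\varnothing$. Consequently, $q$ splits off a hyperbolic plane over $R/\kf$, and $V$ is $k$-rational. By weak approximation, there exists $\overline X\in V(k)\subset(R/\kf)^r$ whose image in $(B_v/\kf B_v)^r$ is as close as we wish to that of $X_v$, for all $v\in S^*$. After multiplying $\overline X$ by a sufficiently divisible element of $\cO_{S\cup\{v_0\}}$ that is close to $1$ at the places of $S$, we may assume that $\overline X$ is the image of an element of $A^r$.

\begin{Step}
Choice of $X$.
\end{Step}

The ideals $A\cap\kf$ and $a^{M+1}A$ of $A$ are comaximal, because $uf\in\kf\cap(1+aA)$. We can thus find $X\in A^r$ with
\[
X\equiv\overline X\bmod\kf\quad\text{and}\quad X\equiv x_0\bmod a^{M+1}A.
\]
Set $\ka:=a^{M+1}(A\cap\kf)$. The image of $X-X_v$ in $(B_v/\ka B_v)^r$ is as small as we wish, and $\ka$ is dense in $\prod_{v\in S^*}\ka B_v$. After modifying $X$ by a vector with coordinates in $\ka$, we may therefore assume that $X$ is as close as we wish to $X_v$ in $B_v^r$, for all $v\in S^*$.

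The two congruences imply that $\lambda:=q(X)/f$ is a nonzero element of $R$. One has $f\cdot(\lambda-1)=q(X)-q(X_v)$ in $B_v$. By Proposition \ref{open}\,(i) and the open mapping theorem, multiplication by $f$ is a homeomorphism from $B_v$ to $fB_v$. So $\lambda$ may be assumed to be close enough to $1$ for Proposition \ref{open}\,(iii) to apply at all $v\in S^*$.

If $v\notin S\cup\{v_0\}$, then $\lambda=uq(X)/(uf)$ is a quotient of two elements of $1+aA_v$ by (\ref{congruence}), and $\alpha\cdot\{\lambda\}=0$ over $F_v$ by Proposition \ref{good}. This also holds for $v=v_0$. By Corollary \ref{hyperbolic}, the form $q\perp-\lambda q$ is hyperbolic, so $q\simeq\lambda q$. It follows that $q$ represents $q(X)/\lambda=-\psi(y)\neq0$, hence that $\vp$ is isotropic.
\end{proof}

\subsection{Forms of rank $8$ and trivial discriminant}

We use the following facts, for which see \cite[\S 16.A]{KMRT}. A Brauer class of period $\leq 2$ and index $\leq 4$ is the class of a biquaternion algebra $D$, hence is the Clifford invariant of an \textit{Albert form} $q$, that is, of a form of rank $6$ and trivial discriminant. The form $q$ is anisotropic if and only if $D$ is a division algebra (Albert). Two Albert forms with the same Clifford invariant are similar (Jacobson). Over any field $E$, the group of similarity factors of $q$ is $E^{*2}\Nrd(D_E^*)$.

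\begin{prop}
\label{rank8}
Let $\vp$ be a form of rank $8$ and trivial discriminant over $F$, with $\ind(\vp)\leq4$. If $\vp$ is locally isotropic, it is isotropic.
\end{prop}

\begin{proof}
Let $D$ and $q$ be associated with $\alpha:=e_2(\vp)$ as above. By Jacobson's theorem, over any field where $\vp$ is isotropic, one has $\vp\simeq h\perp\lambda q$ for some scalar $\lambda$. We will find such a $\lambda$ in $F^*$.

We use the notation of \S\ref{parsetup}, choosing $k'$ so that $\vp$ is also hyperbolic over $k'(C)$. Let $a\in R$ be nonconstant and such that $\vp$ and $q$ extend to unimodular forms, and $D$ to an Azumaya algebra $\cD$, over $R[1/a]$. Let $\Sigma$ be its zero locus. Choose $\lambda_0\in R\setminus\{0\}$ such that $\vp\simeq h\perp\lambda_0q$ over $F_P$ for all $P\in\Sigma$. Fix $N>\max_{P\in\Sigma}\ord_P\lambda_0$, and $u\in a^{1-N}R$ with $u\lambda_0\in1+aR$.

The class $e_3(\vp\perp-\lambda_0q)$ vanishes over $F_v$ for almost all $v$, by Theorem \ref{kato}\,(ii). Indeed, its finitely many nonzero residues on $C$ are Brauer classes of number fields, and it is unramified along almost all fibers of a model of $C$. Choose $S$ so that this vanishing and Proposition \ref{good} hold outside of $S$, so that $a$ and $ua^{N-1}$ lie in $A_S$, and so that $u\lambda_0\in1+aA_S$. Define $v_0$, $A$ and $S^*$ as in the previous proof. If $\lambda\in\lambda_0+a^NA$, then $u\lambda\in1+aA$, and we deduce that
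\begin{equation}
\label{outside}
e_3(\vp\perp-\lambda q)=0\quad\text{over }F_v\text{ for all }v\notin S.
\end{equation}

Fix $v\in S^*$. We claim that there exists $\lambda_v\in\lambda_0+a^NR_v$ with $\vp\simeq h\perp\lambda_vq$ over $F_v$, whose zeros on $U:=\Spec(R_v[1/a])$ are simple.

Start with $\mu\in F_v^*$ such that $\vp\simeq h\perp\mu q$. At a point $Q$ above $\Sigma$, the scalar $\lambda_0/\mu$ is a similarity factor of $q$ over $F_{v,Q}$. The group $\Nrd(D_{F_{v,Q}}^*)$ is open, as it contains the fourth powers. After multiplying $\mu$ by a square chosen by weak approximation, we may thus write $\lambda_0/\mu=\Nrd(d_Q)$ with $d_Q\in D_{F_{v,Q}}^*$, for all these $Q$.

Let now $Q$ be a closed point of $U$. Taking second residues shows that
\begin{equation}
\label{odd}
\text{the reduction of $q$ at $Q$ is hyperbolic if $\ord_Q\mu$ is odd.}
\end{equation}
Over a local field, the index of $\alpha(Q)$ is $1$ or $2$, so it divides $\ord_Q\mu$. Hence there is $d_Q\in D_{F_{v,Q}}^*$ such that $\mu\Nrd(d_Q)$ is a unit, and we take $d_Q=1$ for almost all $Q$. Let $\cI$ be the vector bundle on $U$ with generic fiber $D_{F_v}$ and completions $(\cD\otimes\cO_Q)d_Q$. The function $\mu\Nrd$ is regular on the total space of $\cI$. On each geometric fiber, it is a nonzero multiple of the determinant of $4\times4$ matrices, whose zero locus is smooth outside of a subset of codimension $4$ in the fiber.

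Choose a section of $\cI$ that is close to $d_Q$ at all $Q$ above $\Sigma$. Add to it a general $k_v$-linear combination of finitely many sections that generate $\cI$ and vanish to high order above $\Sigma$. Such sections exist because poles are allowed above $Z$. If $d$ is the result, Bertini's theorem shows that $\lambda_v:=\mu\Nrd(d)$ has simple zeros on $U$. As $\Nrd(d)$ is a similarity factor of $q$, the claim is proven. By (\ref{odd}) applied to $\lambda_v$, the reduction of $q$ is hyperbolic at the zeros of $\lambda_v$ on $U$. In particular, these zeros are split.

Write $\lambda_v=\lambda_0+a^N\delta_v$, and choose a finite-dimensional subspace $H^0(C,\cO_C(mZ))$ of $R$ whose extension to $k_v$ contains $\delta_v$, for all $v\in S^*$. By strong approximation, this subspace contains an element $\delta$ of $A$ that is close to all the $\delta_v$. Set $\lambda:=\lambda_0+a^N\delta$. The function $\lambda/\lambda_v$ takes the value $1$ above $\Sigma$.

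Suppose that $v\in S^*$ is finite. The divisors of $\lambda$ and $\lambda_v$ agree above $\Sigma$. By continuity of roots, the other zeros of $\lambda$ are close to $Z$ or to the zeros of $\lambda_v$ on $U$. By Lemma \ref{splitopen}, all zeros and poles of $\lambda/\lambda_v$ are therefore split, and $\alpha\cdot\{\lambda/\lambda_v\}$ has no residue on $C_v$. In addition, $\lambda/\lambda_v$ is close to $1$, hence a square, in the henselizations at the generic points of the special fiber of a fixed proper regular model. Theorem \ref{kato}\,(ii) shows that $e_3(\vp\perp-\lambda q)=\alpha\cdot\{\lambda/\lambda_v\}$ vanishes over $F_v$.

Suppose that $v\in S^*$ is real. The form $q$ has signature zero in a neighborhood of the real zeros of $\lambda_v$ on $U$. On the compact complement of this neighborhood, the function $\lambda/\lambda_v=1+(\delta-\delta_v)a^N/\lambda_v$ is positive if $\delta$ is close to $\delta_v$. So all signatures of $\vp\perp-\lambda q$ over $F_v$ vanish.

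Together with (\ref{outside}) and Corollary \ref{hyperbolic}, this shows that $\vp\simeq h\perp\lambda q$.
\end{proof}

\subsection{The criterion}

With a form $\vp$ of rank $n\geq 3$ over $F$, we associate a form $\vp^+$ of rank $2\lfloor (n+1)/2\rfloor$ and trivial discriminant as follows. If $n$ is odd, then $\vp^+:=\vp\perp\langle c\rangle$ for the appropriate $c\in F^*$. If $n$ is even and $\vp$ has discriminant $d$, then $\vp^+:=\vp_{F(\sqrt d)}$. The Clifford invariant of $\vp^+$ is the class of a simple factor of $C_0(\vp)$, so $\ind(\vp^+)=\ind(\vp)$ (see \cite[V.2--3]{Lam}).

The field $F(\sqrt d)$ is again the function field of a curve over a number field, and each of its local fields contains a local field of $F$. So $\vp^+$ is locally isotropic if $\vp$ is.

\begin{lem}
\label{plus}
If $\vp^+$ is isotropic, then $\vp$ is isotropic or has a proper subform of even rank $\geq 4$ and trivial discriminant.
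\end{lem}

\begin{proof}
Assume that $\vp$ is anisotropic. If $n$ is odd, then $\vp\simeq q\perp\langle -c\rangle$ for some $q$. If $n$ is even, then $d$ is not a square, and $\vp\simeq q\perp c'\langle 1,-d\rangle$ for some $q$ and $c'$, by \cite[VII.3.1]{Lam}. In both cases, $q$ has positive even rank and trivial discriminant. Being anisotropic, it has rank $\geq 4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
If $\vp=h\perp\tvp$, then $\vp$ is coherently isotropic, and the bound on the index holds because $C_0(\vp)\simeq M_2(C_0(\tvp))$.

Conversely, assume that both conditions are satisfied. By Lemma \ref{enlarge}, the form $\vp^+$ is locally isotropic. Its rank is $4$, $6$ or $8$, and its index is at most $1$, $2$ or $4$ respectively. It is therefore isotropic: in the first case it is similar to the norm form of a split quaternion algebra, in the second Albert's theorem applies, and the third is Proposition \ref{rank8}. We conclude by Lemma \ref{plus} and Theorem \ref{main3}.
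\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Combine Theorem \ref{main2} and Proposition \ref{automatic}.
\end{proof}

\subsection{Cases of the Hasse principle}

\begin{cor}
\label{coros}
Let $\vp$ be a form of rank $n\geq 7$ over $F$ which has hyperbolic signature at no ordering of $F$. Assume one of the following.
\begin{enumerate}[label=(\alph*)]
\item
The form $\vp$ has a subform similar to the norm form of a quaternion algebra over $F$, or to an Albert form over $F$.
\item
The form $\vp$ has a subform similar to a form of rank $5$ defined over $k$.
\item
The form $\vp$ is a tensor product of two forms of rank $\geq 2$.
\item
One has $n\leq 8$, and $\vp$ acquires Witt index $\lfloor n/2\rfloor$ over an extension of $F$ whose degree is not divisible by $8$.
\end{enumerate}
Then $\vp$ is isotropic if and only if it is locally isotropic.
\end{cor}

\begin{proof}
Case (a) follows from Theorem \ref{main3} and Proposition \ref{automatic}. Case (b) reduces to (a) by \cite[Proposition 8]{Pourchet}. So does (c), since a tensor product of two binary forms is similar to a quaternion norm form. In case (d), the algebra $C_0(\vp)$ splits over the given extension, so $\ind(\vp)\leq 4$ and Theorem \ref{main1} applies.
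\end{proof}

\end{document}
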